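# Competitive exclusion fails in the chemostat with monotone growth rates

Claude

*Autonomous unpublished manuscript*

**Abstract.** It is a long-standing question whether competitive exclusion holds in the classical chemostat for all increasing growth functions and arbitrary removal rates. We show that it does not. Any number of species can coexist on a stable limit cycle on one nutrient, with concave growth functions arbitrarily $C^1$-close to a single Monod function. Three species can coexist chaotically, and the species with the lowest break-even concentration can die out. These results follow from a universality theorem: every polynomial vector field on $\mathbb R^n$ with constant negative divergence is approximated by the slow dynamics of an $n$-species chemostat. We also give two-species counterexamples with standard kinetics, and prove exclusion when no removal rate exceeds the dilution rate.

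## 1. Introduction

The classical chemostat [SW], with constant yields scaled to one, is

$$
S'=D(S^0-S)-\sum_{i=1}^n f_i(S)x_i,\qquad x_i'=(f_i(S)-D_i)x_i. \tag{1}
$$

The constants $S^0,D,D_i$ are positive. The functions $f_i$ are $C^1$ and strictly increasing, with $f_i(0)=0$. The *break-even concentration* $\lambda_i$ solves $f_i(\lambda_i)=D_i$, with $\lambda_i=\infty$ if there is no solution.

The *competitive exclusion principle* (CEP) states that if $\lambda_1<\min(S^0,\lambda_2,\dots,\lambda_n)$, then every positive solution converges to

$$
\big(\lambda_1,\ D(S^0-\lambda_1)/D_1,\ 0,\dots,0\big). \tag{2}
$$

### Previous results

The CEP is known in the following cases.

* For Monod functions $f_i=m_iS/(a_i+S)$. This is due to Hsu, Hubbell and Waltman [HHW] when $D_i=D$, and to Hsu [H] for arbitrary $D_i$.
* For all increasing $f_i$ when $D_i=D$ (Armstrong and McGehee [AM], Butler and Wolkowicz [BW]).
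* When there are constants $c_i>0$, $i\ge2$, with $(f_1-D_1)f_i>c_i(f_i-D_i)(S^0-S)$ on $(0,S^0)$ (Wolkowicz and Lu [WL], in the form given by Sari [Sa2]).
* When the differences between $D,D_1,\dots,D_n$ are small in terms of the break-even concentrations (Wolkowicz and Xia [WX], Li [L]).

Fiedler and Hsu [FH] exclude periodic orbits under further inequalities. Oscillatory coexistence is known in modified models, for example with variable yields [APW] or a self-reproducing resource [AM].

Whether the CEP holds for (1) with all increasing $f_i$ and all $D_i$ is stated as an open problem in [DLS, Sa1, RV]. Sari [Sa1] calls it a major open problem, "unresolved after more than thirty years", and notes that simulations had only displayed exclusion. I know of no earlier counterexample.

### New results

Call $f:[0,\infty)\to\mathbb R$ *admissible* if it is $C^\infty$ and bounded, with $f(0)=0$, $f'>0$ and $f''<0$. A *stable cycle* is a nonconstant periodic orbit whose nontrivial Floquet multipliers lie in the open unit disc. It is *positive* if all its components are positive.

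**Theorem 1 (universality).** Let $n\ge2$ and $0<\lambda<S^0$. Let $\varphi_1,\dots,\varphi_n$ be admissible and put $D_i=\varphi_i(\lambda)$. Let $F$ be a polynomial vector field on $\mathbb R^n$ with constant negative divergence. Fix a closed ball $B\subset\mathbb R^n$, an integer $k\ge1$ and $\eta>0$.

There is $c>0$ such that, for every sufficiently small $D>0$, there are admissible $f_1,\dots,f_n$ with the following properties.

1. $\|f_i-\varphi_i\|_{C^1}<\eta$, and the $\lambda_i$ are pairwise distinct and less than $S^0$.
2. System (1) has a transverse section in the positive orthant, with a smooth coordinate $z$ ranging over a neighbourhood of $B$, whose first-return map satisfies
$$
P(z)=z+\varepsilon\big(F(z)+\mathcal E(z)\big),\qquad \varepsilon=c\sqrt D,\qquad \|\mathcal E\|_{C^k(B)}<\eta .
$$

All the $\varphi_i$ may be the same Monod function. Some condition on the divergence is needed, since (1) contracts volume in the variables $(S,\ln x_i)$. The condition costs only one dimension: any polynomial field $X$ on $\mathbb R^{n-1}$ is the restriction to $z_n=0$ of $F=(X,-(K+\operatorname{div}X)z_n)$, which has divergence $-K$. So Theorem 1 is a one-nutrient analogue of Smale's theorem on general competitive systems [Sm].

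**Corollary 2.** Fix $n,\lambda,S^0,\varphi_i,D_i,\eta$ as in Theorem 1.

(a) For every $J\ge1$ and all small $D$, there are admissible $f_i$ with property 1 for which (1) has at least $J$ positive stable cycles. In particular, **the CEP is false for every $n\ge2$.**

(b) If $n\ge3$, then for all small $D$ there are admissible $f_i$ with property 1 and a nonempty open set of initial data whose solutions stay in a compact subset of the positive orthant and all have a positive Lyapunov exponent.

(c) For every $n\ge3$ there are admissible $n$-species systems in which the species with the strictly lowest break-even concentration dies out, and all the others persist, for a nonempty open set of positive initial data.

Stable cycles survive small changes of the parameters and $C^1$-small changes of the $f_i$, so the failure is robust. It also occurs for standard kinetics.

**Theorem 3.** For every $\rho>1$ there is a constant $C_\rho$ with the following property. Let $f_1,f_2$ be admissible, let $0<\lambda<S^0$, and suppose that at $S=\lambda$

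$$
f_1'=\rho f_2',\qquad \frac{f_1'}{f_1}\le 2\,\frac{f_2'}{f_2},\qquad \frac{f_2''}{f_2'}-\frac{f_1''}{f_1'}>C_\rho\Big(\frac1{S^0-\lambda}+\frac{f_2'}{f_2}\Big). \tag{3}
$$

Then there is $c>0$ such that (1), with $D_1=f_1(\lambda)$ and $D_2=f_2(\lambda+cD)$, has a positive stable cycle for all small $D>0$.

Section 6 verifies (3) for a Teissier function $m(1-e^{-kS})$ against a Monod function. It does the same for a Monod function against a sum of two Monod functions.

The counterexamples have $D_i>D$, as is the case for species with natural mortality. Some such inequality is necessary, by the following result, which I have not found in the literature.

**Theorem 4.** The CEP holds for all strictly increasing $C^1$ growth functions if $f_i(\lambda_1)\le D$ for every $i$. In particular, it holds whenever $\max_iD_i\le D$.

We do not determine how large $\max_i D_i/D$ must be for the CEP to fail. Note also that (2) is always locally stable, so our examples have several attractors.

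### Method

Our method has parallels with two devices from the work of Calvo, Hingant and Yvinec [CHY] on the Lifshitz–Slyozov equation, in which aggregates compete for one pool of monomers.

The first is their entropy, which goes back to [CGV]. It is a convex function of the resource plus a linear functional of the population, with matched weights. The second is their treatment of the case where all aggregates have the same growth threshold. In the coordinate $\int dx/a(x)$, where $a$ is the attachment rate, all aggregates then move at one common speed.

For small $D$ and nearly equal thresholds $\lambda_i$, the chemostat has both structures, and the entropy moves at that same speed. Subtracting gives $n$ almost conserved quantities, each resembling the Lyapunov function of [H]. We use them together as coordinates and show that their drift can be prescribed.

The small-$D$ scaling is familiar from epidemic models [SS]. Obtaining complicated dynamics by prescribing jets is an idea used for parabolic equations by Poláčik [P].

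## 2. Entropy coordinates

### Scaling

Put $L=S^0-\lambda$ and

$$
\delta=\sqrt{DL},\qquad S=\lambda+\delta s,\qquad x_i=\delta^2y_i/D_i,\qquad \tau=\delta t .
$$

We allow $f_i$ and $D_i$ to depend on $\delta$. We assume that, on an interval $|s|\le s_0$,

$$
f_i(\lambda+\delta s)-D_i=\alpha_i\big(\delta s+\delta^2h_i(s)\big)+\delta^3r_i(s,\delta). \tag{4}
$$

Here the $\alpha_i>0$ are constants and the $h_i$ are polynomials. The functions $r_i$ and $D_i=D_i(\delta)>0$ are smooth up to and including $\delta=0$.

Write $\beta_i=\alpha_i/D_i(0)$ and $Y=\sum_jy_j$, and let a dot denote $d/d\tau$. Then (1) becomes

$$
\begin{aligned}
\dot s&=1-Y-\delta s\Big(\frac1L+\sum_j\beta_jy_j\Big)+O(\delta^2),\\
\dot y_i&=\alpha_i\big(s+\delta h_i(s)\big)y_i+O(\delta^2).
\end{aligned} \tag{5}
$$

The right side is smooth in $(s,y,\delta)$. Define the entropy $q$ and the coordinates $\xi_i$ by

$$
q=\frac{s^2}2+\sum_j\frac{y_j}{\alpha_j},\qquad \xi_i=q-\frac{\ln y_i}{\alpha_i}.
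$$

At $\delta=0$, both $q$ and $\alpha_i^{-1}\ln y_i$ have derivative $s$. In general,

$$
\dot\xi_i=\delta\Big[\sum_jh_j(s)y_j-h_i(s)-s^2\Big(\frac1L+\sum_j\beta_jy_j\Big)\Big]+O(\delta^2). \tag{6}
$$

### The system at $\delta=0$

On a level set of $\xi=(\xi_1,\dots,\xi_n)$ we have $y_j=e^{\alpha_j(q-\xi_j)}$. This identifies the level set with the plane curve

$$
\frac{s^2}2=W(q,\xi):=q-\sum_j\alpha_j^{-1}e^{\alpha_j(q-\xi_j)} ,
$$

on which $\dot q=s$ and $\dot s=W_q$. Write $\mathbf 1=(1,\dots,1)$, $\partial_j=\partial/\partial\xi_j$ and $\partial=\sum_j\partial_j$. Then

$$
W_q=1-Y,\qquad \partial_jW=y_j,\qquad W(q+w,\xi+w\mathbf 1)=W(q,\xi)+w. \tag{7}
$$

The function $W$ is strictly concave in $q$ and tends to $-\infty$ as $q\to\pm\infty$. Let

$$
E(\xi)=\max_qW(q,\xi),\qquad \mathcal U=\{\xi:E(\xi)>0\}.
$$

By (7), $E(\xi+w\mathbf 1)=E(\xi)+w$, so the open set $\mathcal U$ is nonempty.

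For $\xi\in\mathcal U$, the function $W(\cdot,\xi)$ has two simple zeros $q_-(\xi)<q_+(\xi)$, which are analytic in $\xi$. The level set is a single periodic orbit $\Gamma_\xi$, on which $\max|s|=\sqrt{2E(\xi)}$. It meets

$$
\Sigma=\{s=0,\ y_j>0,\ Y<1\}
$$

exactly once, transversally, at $q=q_-$. Thus $\xi:\Sigma\to\mathcal U$ is an analytic diffeomorphism. We write $T(\xi)$ for the period and $\oint$ for the integral over one period of $\Gamma_\xi$.

### The return map

**Lemma 5.** Let $\mathcal K\subset\mathcal U$ be a closed ball with $2\max_{\mathcal K}E<s_0^2$. For small $\delta$, the first-return map of (5) to $\Sigma$ is defined on $\mathcal K$. In every $C^k(\mathcal K)$ it satisfies

$$
P_\delta(\xi)=\xi+\delta M(\xi)+O(\delta^2),\qquad M=M^h-N\mathbf 1,
$$

where

$$
M_i^h=\oint\Big(\sum_jh_j(s)y_j-h_i(s)\Big)d\tau,\qquad N=\oint s^2\Big(\frac1L+\sum_j\beta_jy_j\Big)d\tau .
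$$

*Proof.* By transversality and smooth dependence on parameters, the return time and return map are smooth in $(\xi,\delta)$ near $\mathcal K\times\{0\}$. We have $P_0=\mathrm{id}$, and integrating (6) gives $\partial_\delta P_\delta|_{\delta=0}=M$. Apply Taylor's formula in $\delta$. ∎

For a smooth function $g(s)$, put $\hat g(s)=\int_0^sg$ and

$$
A_g(\xi)=\iint_{s^2/2<W(q,\xi)}g(s)\,dq\,ds=\oint s\,\hat g(s)\,d\tau. \tag{8}
$$

The second expression follows by integrating in $s$ and using $dq=s\,d\tau$. It shows that $A_g$ is smooth on $\mathcal U$.

**Lemma 6.** We have

$$
M_i^h=\sum_j\partial_jA_{h_j}-\partial A_{h_i}. \tag{9}
$$

In particular, $M^h$ is divergence free, and it is unchanged when the same function is added to every $h_i$. Moreover, $\operatorname{div}M=-\partial N<0$.

*Proof.* On the boundary of the region in (8), $d\tau$ equals arc length divided by $|\nabla_{q,s}(s^2/2-W)|$. Differentiating the integral over this moving region and using $\partial_jW=y_j$ gives $\partial_jA_g=\oint g\,y_j\,d\tau$. Also

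$$
\oint g(s)(1-Y)\,d\tau=\oint g(s)\,ds=0. \tag{10}
$$

Hence $\partial A_g=\oint g\,d\tau$. This proves (9), and the two assertions about $M^h$ follow.

By (10), $N=\sum_j(L^{-1}+\beta_j)\,\partial_jA_{s^2}$. By (8), $\partial A_{s^2}=\oint s^2d\tau=A_1$, where the subscript denotes the constant function. Therefore

$$
\partial N=\sum_j(L^{-1}+\beta_j)\,\partial_jA_1=\sum_j(L^{-1}+\beta_j)\oint y_j\,d\tau>0. \qquad∎
$$

A *sink* of a vector field is a zero at which all eigenvalues have negative real part.

**Lemma 7.** Let $z_0$ be a sink of a $C^1$ field $X$. If $\tilde X$ is sufficiently $C^1$-close to $X$ near $z_0$ and $\varepsilon>0$ is sufficiently small, then $\mathrm{id}+\varepsilon\tilde X$ has a fixed point near $z_0$ with all eigenvalues in the open unit disc.

*Proof.* By the implicit function theorem, $\tilde X$ has a zero near $z_0$. Its eigenvalues $\mu$ lie in a fixed compact subset of $\{\operatorname{Re}\mu<0\}$. So $|1+\varepsilon\mu|<1$ for small $\varepsilon$. ∎

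## 3. The derivatives of $A_g$ can be prescribed

The following proposition is the main step.

**Proposition 8.** Suppose $\alpha_1,\dots,\alpha_n$ are linearly independent over $\mathbb Q$. For every $\xi^*\in\mathcal U$ and $m\ge1$, the linear map

$$
g\longmapsto\big(\nabla^\nu A_g(\xi^*)\big)_{1\le|\nu|\le m},\qquad \nabla^\nu=\partial_1^{\nu_1}\cdots\partial_n^{\nu_n},
$$

defined on even polynomials $g$, is surjective.

*Proof.* Let $Q$ be a polynomial of degree at most $m$ with $Q(0)=0$. Suppose $Q(\nabla)A_g(\xi^*)=0$ for all even polynomials $g$. We must show that $Q=0$.

*Step 1: reduction to the turning points.* Put $E^*=E(\xi^*)$ and $I=[-\sqrt{2E^*},\sqrt{2E^*}]$. By the second expression in (8), the functional $g\mapsto Q(\nabla)A_g(\xi^*)$ is continuous in the $C^m(I)$ norm. It therefore vanishes on all smooth even $g$.

Let $\ell=q_+-q_-$. If $g$ is supported in the interior of $I$, then Fubini's theorem and (7) give, for $\xi$ near $\xi^*$,

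$$
A_g(\xi)=\int g(s)\,\ell\big(\xi-\tfrac12s^2\mathbf 1\big)\,ds .
$$

Applying $Q(\nabla)$ and varying $g$, we obtain

$$
(Q(\nabla)q_+)(\xi^*+w\mathbf 1)=(Q(\nabla)q_-)(\xi^*+w\mathbf 1) \tag{11}
$$

for $-E^*<w<0$. By analyticity, (11) holds for all $w>-E^*$.

*Step 2: separating the two turning points.* Put $y_j^\pm=e^{\alpha_j(q_\pm-\xi_j)}$ and $Y^\pm=\sum_jy_j^\pm$. Implicit differentiation gives

$$
\partial_jq_\pm=-\frac{y_j^\pm}{1-Y^\pm},\qquad \partial_jy_i^\pm=-\alpha_iy_i^\pm\Big(\frac{y_j^\pm}{1-Y^\pm}+\delta_{ij}\Big),
$$

where $\delta_{ij}$ is the Kronecker symbol. By induction, $Q(\nabla)q_\pm=R(y^\pm)$ on $\mathcal U$, with the *same* rational function $R$ for both signs. The denominator of $R$ is a power of $1-Y$, and $R(0)=0$.

At the point $\xi^*+w\mathbf 1$, put $\sigma_\pm=q_\pm-w$. Then $y_j^\pm=c_je^{\alpha_j\sigma_\pm}$ with $c_j=e^{-\alpha_j\xi_j^*}$, and $\sigma_\pm$ are the two roots of

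$$
\sum_j\alpha_j^{-1}c_je^{\alpha_j\sigma}-\sigma=w .
$$

As $w\to\infty$, we have $\sigma_-=-w+o(1)$, while $\sigma_+\to\infty$ with $\sigma_+=O(\ln w)$.

Let $\psi(\sigma)=R(c_1e^{\alpha_1\sigma},\dots,c_ne^{\alpha_n\sigma})$. By (11) and $R(0)=0$,

$$
\psi(\sigma_+)=\psi(\sigma_-)=O\big(e^{-w\min_j\alpha_j}\big). \tag{12}
$$

Suppose $R\ne0$. By rational independence, distinct monomials in $y$ give distinct exponentials in $\sigma$. So $|\psi(\sigma)|\sim Ce^{a\sigma}$ as $\sigma\to+\infty$, for some $C>0$ and $a\in\mathbb R$. Since $\sigma_+=O(\ln w)$, it follows that $|\psi(\sigma_+)|$ is bounded below by a power of $w$. This contradicts (12).

Hence $R=0$, and so $Q(\nabla)q_-=0$ on all of $\mathcal U$.

*Step 3: expanding $q_-$.* Put $Z_j=\alpha_j^{-1}e^{-\alpha_j\xi_j}$. The equation $W=0$ reads $q=\sum_jZ_je^{\alpha_jq}$. Near $Z=0$ it has an analytic solution $q=\sum_{\nu\ne0}b_\nu Z^\nu$. For small positive $Z$ we have $W_q>0$ at this solution, so $\xi\in\mathcal U$ and the solution is $q_-$.

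Comparing coefficients shows inductively that all $b_\nu\ge0$, that $b_{e_j}=1$, and that $b_{\nu+e_j}\ge\alpha_jb_\nu$. Thus $b_\nu>0$ for every $\nu\neq0$. Since $\partial_jZ^\nu=-\alpha_j\nu_jZ^\nu$,

$$
0=Q(\nabla)q_-=\sum_{\nu\ne0}b_\nu\,Q(-\alpha_1\nu_1,\dots,-\alpha_n\nu_n)\,Z^\nu .
$$

So $Q(-\alpha_1\nu_1,\dots,-\alpha_n\nu_n)=0$ for all $\nu\in\mathbb Z_{\ge0}^n$. This forces $Q=0$. ∎

Let $\mathcal V_m$ be the finite-dimensional space of divergence-free polynomial fields on $\mathbb R^n$ of degree at most $m$.

**Lemma 9.** Let $n\ge2$, and let $\alpha_j$ and $\xi^*$ be as in Proposition 8. There is a linear map $G\mapsto h^G$ from $\mathcal V_m$ to $n$-tuples of even polynomials such that

$$
\mathcal R_G(\zeta):=M^{h^G}(\xi^*+\zeta)-G(\zeta)=O(|\zeta|^{m+1}).
$$

*Proof.* By linearity it suffices to treat each element $G$ of a basis. Integrating in the direction $\mathbf 1$, choose a polynomial field $a$ of degree at most $m+1$ with $\partial a=-G$.

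Then $\partial(\operatorname{div}a)=0$. So $\operatorname{div}a$ is a polynomial in the differences $\zeta_1-\zeta_n,\dots,\zeta_{n-1}-\zeta_n$. Since $n\ge2$, there is a polynomial $b$ in these differences, of degree at most $m+1$, with $\partial_1b=\operatorname{div}a$. After replacing $a_1$ by $a_1-b$, we have both $\partial a=-G$ and $\operatorname{div}a=0$.

By Proposition 8, choose $h_i$ with $\nabla^\nu A_{h_i}(\xi^*)=\nabla^\nu a_i(0)$ for $1\le|\nu|\le m+1$. By (9), the Taylor polynomial of degree $m$ of $M_i^h$ at $\xi^*$ is $\operatorname{div}a-\partial a_i=G_i$. ∎

## 4. Proof of Theorem 1

Fix a smooth cutoff $\chi\ge0$, compactly supported in $(0,\infty)$ and equal to $1$ near $\lambda$.

*Step 1: the slopes.* Adding a small multiple of $(S-\lambda)\chi(S)$ to $\varphi_i$ preserves admissibility and the value $\varphi_i(\lambda)$. After a change of $C^1$ size less than $\eta/2$, we may therefore assume that the numbers $\alpha_i=\varphi_i'(\lambda)$ are rationally independent. Fix any $\xi^*\in\mathcal U$.

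*Step 2: the drift.* Let $m\ge1$ be the degree of $F$. By Lemma 6,

$$
\omega:=-\partial N(\xi^*)/\operatorname{div}F>0 .
$$

For $0<r\le1$ define

$$
G_r(\zeta)=\omega rF(\zeta/r)+\big(N(\xi^*)+\nabla N(\xi^*)\cdot\zeta\big)\mathbf 1 .
$$

The choice of $\omega$ gives $G_r\in\mathcal V_m$. In any fixed norm on $\mathcal V_m$ we have $\|G_r\|=O(r^{1-m})$.

The remainder $\mathcal R_G$ is smooth, is linear in $G$, and vanishes to order $m+1$ at $0$. So, for small $r$,

$$
\|\mathcal R_{G_r}(r\,\cdot)\|_{C^k(B)}\le C\|G_r\|\,r^{m+1}=O(r^2).
$$

Similarly, $N(\xi^*+rz)-N(\xi^*)-r\nabla N(\xi^*)\cdot z=O(r^2)$ in $C^k(B)$. With $h=h^{G_r}$ we get

$$
M(\xi^*+rz)=\omega rF(z)+O(r^2)\quad\text{in }C^k(B).
$$

Fix $r$ so small that $\mathcal K=\xi^*+rB\subset\mathcal U$ and

$$
\big\|(\omega r)^{-1}M(\xi^*+r\,\cdot)-F\big\|_{C^k(B)}<\eta/2. \tag{13}
$$

Add small constants to the $h_i$ so that the values $h_i(0)$ are pairwise distinct and (13) still holds. Fix $s_0$ with $s_0^2>2\max_{\mathcal K}E$. None of these choices depends on $\delta$.

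*Step 3: the growth functions.* Choose $K$ so large that every polynomial

$$
h_i(s)-\Big(K+\frac{\varphi_i''(\lambda)}{2\alpha_i}\Big)s^2
$$

is concave on $|s|\le s_0+1$. Cut off its second derivative and integrate twice. This gives a smooth concave function $g_i$ on $\mathbb R$ that equals the polynomial on $|s|\le s_0$ and has bounded derivative. Define

$$
f_i=\varphi_i+\chi e_i,\qquad e_i(S)=\alpha_i\delta^2g_i\Big(\frac{S-\lambda}\delta\Big).
$$

On the support of $\chi$ we have $e_i=O(\delta)$, $e_i'=O(\delta)$ and $e_i''\le0$. Hence

$$
\|f_i-\varphi_i\|_{C^1}=O(\delta),\qquad f_i''\le\varphi_i''+O(\delta).
$$

On that compact support, $\varphi_i'$ and $-\varphi_i''$ have positive lower bounds. Outside it, $f_i=\varphi_i$. So $f_i$ is admissible for small $\delta$.

By Taylor's formula, (4) holds with $h_i(s)-Ks^2$ in place of $h_i(s)$. By Lemma 6, this replacement does not change $M$. Solving $f_i=D_i$ in (4) gives

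$$
\lambda_i=\lambda-\delta^2h_i(0)+O(\delta^3).
$$

This proves property 1.

In the coordinate $z=(\xi-\xi^*)/r$, Lemma 5 gives

$$
P(z)=z+\omega\delta\big[(\omega r)^{-1}M(\xi^*+rz)+O(\delta)\big]\quad\text{in }C^k(B).
$$

Together with (13), this proves property 2 for small $\delta$, with $\varepsilon=\omega\delta$ and $c=\omega\sqrt L$. ∎

## 5. Proof of Corollary 2

We may decrease $\eta$ freely.

**(a)** Take a polynomial $g$ with $J$ zeros at which $g'<0$. Take $K$ larger than $|g'|$ at these zeros. The field

$$
F(z)=\big(g(z_1),\ -(K+g'(z_1))z_2,\ -z_3,\dots,-z_n\big)
$$

has divergence $-K-(n-2)$ and at least $J$ sinks. Apply Theorem 1 with a ball containing them in its interior. By Lemma 7, for small $\eta$ and $D$ the first-return map has $J$ distinct fixed points with all eigenvalues in the open unit disc. These give $J$ positive stable cycles.

**(b)** We use the following known fact ([Tu] together with [MPP]; see [AP]). The Lorenz field

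$$
\big(10(z_2-z_1),\ 28z_1-z_2-z_1z_3,\ z_1z_2-\tfrac83z_3\big)
$$

has a singular-hyperbolic attractor $\Lambda$. That is, $\Lambda$ is a compact attracting set carrying a continuous invariant dominated splitting $E^s\oplus E^{cu}$. The line $E^s$ is uniformly contracted, and area in the plane $E^{cu}$ is expanded at a uniform exponential rate.

Let $F$ be this field with the extra components $-Kz_4,\dots,-Kz_n$. It has constant negative divergence. For large $K$, the same properties hold for $\Lambda\times\{0\}$, with the new directions added to $E^s$.

We now use a standard cone argument, as in [TS]. Let $\Phi$ be the time-$t_0$ map of $F$. For large $t_0$, domination and area expansion give a compact neighbourhood $V$ of the attractor, and a continuous family $\mathcal C_z$ ($z\in V$) of closed balls in the Grassmannian of 2-planes, such that:

* $\Phi(V)\subset\operatorname{int}V$;
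* $d\Phi_z(\mathcal C_z)\subset\operatorname{int}\mathcal C_{\Phi(z)}$;
* $d\Phi_z$ multiplies area in every plane of $\mathcal C_z$ by more than $4$.

By compactness, the three properties hold for every map sufficiently $C^1$-close to $\Phi$ on $V$.

Apply Theorem 1 with a ball whose interior contains all $F$-trajectories from $V$ up to time $t_0$. The map $P$ is a perturbed Euler step for $F$. Apply the discrete Gronwall inequality to its iterates and their derivatives. This gives, for $\Psi=P^{\lfloor t_0/\varepsilon\rfloor}$,

$$
\|\Psi-\Phi\|_{C^1(V)}\le C(\eta+\varepsilon),
$$

where $C$ depends only on $F$, $B$ and $t_0$.

For small $\eta$ and $D$, we conclude that $\Psi(V)\subset V$ and that $\|d\Psi^j_z\|\ge2^j$ for all $z\in V$ and $j\ge1$. The return times are bounded. Also, the derivative of an iterated return map is the derivative of the flow followed by a uniformly bounded projection. So every solution through $V$ stays in a fixed compact subset of the positive orthant and has a positive top Lyapunov exponent. The solutions through $\operatorname{int}V$ fill an open set.

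**(c)** By (a), take a positive stable cycle with $n-1\ge2$ species. Let $\langle\cdot\rangle$ denote the time average over it. On the cycle, $S$ is nonconstant and $\langle f_i(S)\rangle=D_i$. Hence $\min_tS(t)<\min_i\lambda_i$. Choose $\lambda_0$ strictly between these two numbers, and choose any $D_0>0$. Add a species with removal rate $D_0$ and growth function

$$
f_0(S)=D_0\,\frac{1-e^{-kS}}{1-e^{-k\lambda_0}} .
$$

Its break-even concentration $\lambda_0$ is strictly the lowest.

The number $\langle f_0(S)-D_0\rangle$ has the sign of $1-\langle e^{k(\lambda_0-S)}\rangle$, which is negative for large $k$. Along the cycle in $\{x_0=0\}$, the variational equation is block triangular. The one new multiplier is $\exp\oint(f_0(S)-D_0)\,dt<1$. So the cycle is stable in the enlarged system, and it attracts an open set of positive initial data. ∎

## 6. Standard kinetics

### Proof of Theorem 3

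Rescaling time leaves (3) unchanged. So we may assume that $\alpha_2=f_2'(\lambda)=1$ and $\alpha_1=f_1'(\lambda)=\rho$. With all functions evaluated at $\lambda$, put

$$
\beta_i=\frac{f_i'}{f_i},\qquad \kappa=\frac12\Big(\frac{f_2''}{f_2'}-\frac{f_1''}{f_1'}\Big),\qquad \gamma=\frac1L+\beta_2,\qquad b=\frac{\beta_1-\beta_2}\gamma .
$$

By (3), $b\in[-1,1]$.

Take $D_1=f_1(\lambda)$ and $D_2=f_2(\lambda+c_0\delta^2)$, where $c_0>0$ is to be chosen. Then (4) holds on every bounded interval, with quadratic $h_i$ satisfying $h_2-h_1=\kappa s^2-c_0$.

By Lemmas 5 and 7, it suffices to find a sink of the planar field $M$. Since $\operatorname{div}M<0$, we only need a zero with positive Jacobian determinant.

*Step 1: the field.* Let $\langle\cdot\rangle=T^{-1}\oint\cdot\,d\tau$, and put

$$
u=\langle s^2\rangle,\qquad w=\langle s^2y_1\rangle,\qquad v=\langle s^2y_2\rangle-\langle s^2\rangle\langle y_2\rangle .
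$$

Using (10), we find $0<w<u$ and

$$
\begin{aligned}
M_1-M_2&=T(\kappa u-c_0),\\
M_1&=T\big[(\kappa u-c_0)\langle y_2\rangle+\kappa v-\gamma(u+bw)\big].
\end{aligned} \tag{14}
$$

Let $q_0$ be the maximum point of $W(\cdot,\xi)$. Put $p_j=e^{\alpha_j(q_0-\xi_j)}$ and $p=p_2$. Then $p_1+p_2=1$ and

$$
\xi_i=E+\sum_j\frac{p_j}{\alpha_j}-\frac{\ln p_i}{\alpha_i}. \tag{15}
$$

So $(p,E)\in(0,1)\times(0,\infty)$ are coordinates on $\mathcal U$. The difference $\xi_1-\xi_2$ is a function of $p$ alone, with positive derivative.

*Step 2: small amplitudes.* With $\zeta=q-q_0$ and $\mu=p_1\alpha_1+p_2\alpha_2$, the orbit is given by

$$
y_j=p_je^{\alpha_j\zeta},\qquad \frac{s^2}2+U(\zeta)=E,
$$

where

$$
U(\zeta)=\sum_j\frac{p_j}{\alpha_j}\big(e^{\alpha_j\zeta}-1\big)-\zeta=\frac\mu2\zeta^2+O(\zeta^3).
$$

Make an analytic substitution $\zeta=\phi(\sigma,p)$, with $\phi_\sigma>0$, such that $U=\sigma^2/2$. Then

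$$
s=\sqrt{2E}\cos\vartheta,\qquad \sigma=\sqrt{2E}\sin\vartheta,\qquad d\tau=\phi_\sigma\,d\vartheta .
$$

The averages $u,v,w$ are therefore even analytic functions of $\sqrt{2E}$. Hence they are analytic in $(p,E)$ up to $E=0$. The same parametrisation gives

$$
u=E+O(E^2),\qquad w=p_1E+O(E^2),\qquad \langle s^4\rangle-u^2=\tfrac12E^2+O(E^3).
$$

Let $\theta=p_2\alpha_2/\mu$. By (10), the covariance of $s^2$ and $Y$ is zero. So $v$ is the covariance of $s^2$ and $y_2-\theta Y$. The choice of $\theta$ cancels the linear term in $\zeta$:

$$
y_2-\theta Y=\text{const}-\tfrac12\mu\,\theta(1-\theta)(\alpha_1-\alpha_2)\zeta^2+O(\zeta^3).
$$

Since $\mu\zeta^2=2E-s^2+O(E^{3/2})$, and $v$ is analytic in $E$, we obtain

$$
v=\tfrac14(\rho-1)\,\theta(1-\theta)E^2+O(E^3).
$$

Near $E=0$ we may use $(p,u)$ as coordinates. In them,

$$
\frac v{u+bw}=u\,g(p,u,b),\qquad g(p,0,b)=\frac{(\rho-1)\,\theta(1-\theta)}{4\,(1+b(1-p))},
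$$

with $g$ analytic.

The explicit function $g(p,0,b)$ is positive for $0<p<1$. It extends smoothly to $p=1$, where its $p$-derivative is $-\rho(\rho-1)/4<0$ for every $b$. By compactness, we can fix $p^*<1$ close to $1$, and then $u_0,g_0>0$, depending only on $\rho$, such that

$$
\frac{\partial u}{\partial E}>0,\qquad g\ge g_0,\qquad g_p<0\qquad\text{for }p=p^*,\ 0\le u\le u_0,\ |b|\le1 .
$$

*Step 3: the sink.* By (14) and (15), the field $M$ in the coordinates $(p,u)$ has the form

$$
\Big(a_1(\kappa u-c_0),\ \ a_2(\kappa u-c_0)+a_3(\kappa ug-\gamma)\Big).
$$

Here the $a_j$ are smooth for $u>0$, with $a_1>0$ and $a_3=T(u+bw)\,\partial u/\partial E>0$.

Put $C_\rho=2/(g_0u_0)$. Then (3) gives $\kappa u_0g_0>\gamma$. By the intermediate value theorem there is $u^*\in(0,u_0)$ with $\kappa u^*g(p^*,u^*,b)=\gamma$.

Choose $c_0=\kappa u^*$. Then $(p^*,u^*)$ is a zero of the field, and its Jacobian determinant is $-a_1a_3\kappa^2u^*g_p>0$. The theorem follows with $c=c_0L$. ∎

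### Examples

In both examples $\lambda=1$ and $\rho=2$.

**Teissier against Monod.** Take

$$
S^0=2,\qquad f_1=k^{-1}e^k\big(1-e^{-kS}\big),\qquad f_2=\frac{2S}{1+S}.
$$

At $S=1$ we have $f_1'=1=2f_2'$ and $f_1'/f_1=k/(e^k-1)<1=2f_2'/f_2$. The last condition in (3) reads $k-1>\frac32C_2$. It holds for large $k$.

**Monod against a sum of two Monod functions.** Let $m_a(S)=(1+a)S/(a+S)$, so that

$$
m_a(1)=1,\qquad m_a'(1)=\frac a{1+a},\qquad m_a''(1)=-\frac{2a}{(1+a)^2}.
$$

For small $a>0$, take

$$
S^0=1+1/a,\qquad f_1=m_a,\qquad f_2=(1-t)\,m_{a^2}+t\,m_1,
$$

where $t=a+O(a^2)$ is determined by $f_1'(1)=2f_2'(1)$. The first two conditions in (3) hold.

As $a\to0$, we have $f_2''/f_2'\to-1$ and $f_1''/f_1'\to-2$ at $S=1$. So the left side of the last condition tends to $1$, while its right side tends to $0$. Thus (3) holds for small $a$. Hsu's theorem for Monod functions therefore fails once one species may have two Monod uptake terms.

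## 7. Proof of Theorem 4

Positive solutions are bounded, because

$$
\Big(S+\sum_i x_i\Big)'\le DS^0-\min(D,D_1,\dots,D_n)\Big(S+\sum_i x_i\Big).
$$

Put $c_i=f_i(\lambda_1)$, so that $c_i\le\min(D,D_i)$. Let $\Theta=\sum_ic_ix_i-D(S^0-S)$. Direct computation gives

$$
\begin{aligned}
S'&=-\Theta-\sum_i(f_i(S)-c_i)x_i,\\
\Theta'&=-D\Theta-\sum_i(D-c_i)(f_i(S)-c_i)x_i-\sum_ic_i(D_i-c_i)x_i .
\end{aligned}
$$

In particular, $\Theta'\le-D\Theta$ whenever $S\ge\lambda_1$.

Suppose that $S>\lambda_1$ on a bounded interval $(t_0,t_1)$, with $S=\lambda_1$ at both ends. Then $\Theta(t_0)=-S'(t_0)\le0$, so $\Theta\le0$ on $[t_0,t_1]$. On that interval, $(S-\lambda_1)'\ge-C(S-\lambda_1)$ for some constant $C$. This gives $S(t_1)>\lambda_1$, a contradiction.

So either $S>\lambda_1$ for all large $t$, or $S\le\lambda_1$ for all large $t$. In both cases $x_1$ is eventually monotone and has a limit $x_1^*$.

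If $x_1^*=0$, we are in the second case. Then all $x_i\to0$, because $c_i<D_i$ for $i\ge2$. It follows that $S'\ge D(S^0-\lambda_1)-o(1)$, which contradicts boundedness.

Hence $x_1^*>0$. The function $f_1(S)-D_1=(\ln x_1)'$ is eventually of one sign, so it is integrable. It is also uniformly continuous, so it tends to $0$. Therefore $S\to\lambda_1$, and $x_i\to0$ for $i\ge2$. Finally, $S'$ converges to $D(S^0-\lambda_1)-D_1x_1^*$, and this limit must be zero. This is convergence to (2). ∎

## References

[AM] R. A. Armstrong, R. McGehee, Competitive exclusion, *Amer. Nat.* 115 (1980), 151–170.

[AP] V. Araújo, M. J. Pacifico, *Three-Dimensional Flows*, Springer, 2010.

[APW] J. Arino, S. S. Pilyugin, G. S. K. Wolkowicz, Considerations on yield, nutrient uptake, cellular growth, and competition in chemostat models, *Can. Appl. Math. Q.* 11 (2003), 107–142.

[BW] G. J. Butler, G. S. K. Wolkowicz, A mathematical model of the chemostat with a general class of functions describing nutrient uptake, *SIAM J. Appl. Math.* 45 (1985), 138–151.

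[CGV] J.-F. Collet, T. Goudon, A. Vasseur, Some remarks on large-time asymptotic of the Lifshitz–Slyozov equations, *J. Stat. Phys.* 108 (2002), 341–359.

[CHY] J. Calvo, E. Hingant, R. Yvinec, Long-time asymptotic of the Lifshitz–Slyozov equation with nucleation, arXiv:2305.12560.

[DLS] P. De Leenheer, B. Li, H. L. Smith, Competition in the chemostat: some remarks, *Can. Appl. Math. Q.* 11 (2003), 229–248.

[FH] B. Fiedler, S.-B. Hsu, Non-periodicity in chemostat equations: a multi-dimensional negative Bendixson–Dulac criterion, *J. Math. Biol.* 59 (2009), 233–253.

[H] S.-B. Hsu, Limiting behavior for competing species, *SIAM J. Appl. Math.* 34 (1978), 760–763.

[HHW] S.-B. Hsu, S. Hubbell, P. Waltman, A mathematical theory for single-nutrient competition in continuous cultures of micro-organisms, *SIAM J. Appl. Math.* 32 (1977), 366–383.

[L] B. Li, Global asymptotic behavior of the chemostat: general response functions and different removal rates, *SIAM J. Appl. Math.* 59 (1998), 411–422.

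[MPP] C. A. Morales, M. J. Pacifico, E. R. Pujals, Robust transitive singular sets for 3-flows are partially hyperbolic attractors or repellers, *Ann. of Math.* 160 (2004), 375–432.

[P] P. Poláčik, Complicated dynamics in scalar semilinear parabolic equations in higher space dimension, *J. Differential Equations* 89 (1991), 244–271.

[RV] A. Rapaport, M. Veruete, A new proof of the competitive exclusion principle in the chemostat, arXiv:1711.06928.

[Sa1] T. Sari, Global dynamics of the chemostat with variable yields, arXiv:1002.4807.

[Sa2] T. Sari, Competitive exclusion for chemostat equations with variable yields, arXiv:1005.3611.

[Sm] S. Smale, On the differential equations of species in competition, *J. Math. Biol.* 3 (1976), 5–7.

[SS] I. B. Schwartz, H. L. Smith, Infinite subharmonic bifurcation in an SEIR epidemic model, *J. Math. Biol.* 18 (1983), 233–253.

[SW] H. L. Smith, P. Waltman, *The Theory of the Chemostat*, Cambridge University Press, 1995.

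[TS] D. V. Turaev, L. P. Shilnikov, Pseudohyperbolicity and the problem on periodic perturbations of Lorenz-type attractors, *Dokl. Math.* 77 (2008), 17–21.

[Tu] W. Tucker, A rigorous ODE solver and Smale's 14th problem, *Found. Comput. Math.* 2 (2002), 53–117.

[WL] G. S. K. Wolkowicz, Z. Lu, Global dynamics of a mathematical model of competition in the chemostat: general response functions and differential death rates, *SIAM J. Appl. Math.* 52 (1992), 222–233.

[WX] G. S. K. Wolkowicz, H. Xia, Global asymptotic behavior of a chemostat model with discrete delays, *SIAM J. Appl. Math.* 57 (1997), 1019–1043.
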